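\documentclass[12pt]{article}
\usepackage[top=1in, bottom=1in, left=1in, right=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diag}{diag}

\title{Infinitely many spectral gaps for periodic media of arbitrarily low contrast}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
We show that a periodic medium in dimension $d\geq 2$ can have infinitely many spectral gaps, so that the Bethe--Sommerfeld property of Schr\"odinger operators does not extend to acoustic and photonic crystals with continuous coefficients. We construct refractive indices, H\"older continuous of every order below $1/2$ and arbitrarily close to a constant, whose spectrum has finite Lebesgue measure. The exponent $1/2$ is sharp among separable indices. The first order variation of a Bloch eigenvalue is a boundary term, and we suppress it with a microstructure placed along the boundary of the period cell. By homogenization we deduce that a generic periodic mixture of any two distinct dielectrics in the plane has infinitely many gaps common to both polarizations. We also give an example for the Maxwell system in three dimensions.
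\end{abstract}

\section{Introduction}
The spectrum of a periodic elliptic operator is a union of bands, and the gaps between them are the frequencies at which no wave propagates. In one dimension there are typically infinitely many gaps. Bethe and Sommerfeld conjectured that in higher dimensions the bands of a periodic Schr\"odinger operator eventually overlap, so that only finitely many gaps are open. After proofs in dimensions two and three, see for example \cite{DaTr,Sk}, the conjecture was established for smooth potentials in every dimension by Parnovski \cite{Pa}. Parnovski and Sobolev \cite{PaSo} extended it to a large class of lower order perturbations of powers of the Laplacian. These results do not apply to classical waves, for which the periodic coefficient enters the principal part of the operator.

\medskip
\noindent
To be specific, let $n$ be a periodic refractive index on $\R^d$, $d\geq2$, bounded above and below by positive constants, and let $\tau=k^2$ be the square of the wave number. The two basic scalar models are
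\begin{align}
\Delta u+\tau n u&=0\qquad\text{in }\R^d,\label{Epol}\\
\nabla\cdot\frac1n\nabla u+\tau u&=0\qquad\text{in }\R^d.\label{Hpol}
\end{align}
For $d=2$ they describe the two polarizations of light in the plane of a photonic crystal with permittivity $n$, and a gap in the union of their spectra is called complete. Whether such media have only finitely many gaps is the Bethe--Sommerfeld problem for photonic crystals; we refer to \cite{Ku1,Ku2,Vo} for background. Vorobets \cite{Vo} gave a positive answer in the plane for sufficiently smooth indices of the separable form $n_1(x_1)+n_2(x_2)$. In the other direction, gaps have been constructed for scalar and Maxwell operators in \cite{FiKu,Fi,Gr,HeLi,Zh}. These constructions use coefficients of high contrast, and for each fixed medium they exhibit finitely many gaps. We know of no earlier example with infinitely many gaps and uniformly elliptic coefficients on $\R^d$, $d\geq 2$. A related question is how much contrast a complete gap requires. Numerical designs in the plane reach a ratio of about $2.1$ between the values of $\sqrt n$ \cite{CeFa}, while the physical arguments of \cite{Ma} suggest that superposing many gratings lowers the contrast needed to open a gap.

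\medskip
\noindent
In this work we answer the Bethe--Sommerfeld question in the negative for continuous media and for two-phase media. Near every smooth index there is one, H\"older continuous of every order $\alpha<1/2$, for which the lengths of all the bands of (\ref{Epol}) have a finite sum (Theorem \ref{thm:finite}). For any two distinct materials, however close, a Baire generic periodic mixture has infinitely many gaps common to (\ref{Epol}) and (\ref{Hpol}), and so does a generic continuous index (Theorem \ref{thm:generic}). In particular there is no contrast threshold for complete gaps in the plane. The first of these examples can be taken separable, whereas a separable index of class $C^\alpha$ with $\alpha>1/2$ has finitely many gaps (Theorem \ref{thm:sep}). Finally, the three dimensional Maxwell operator has infinitely many gaps for suitable H\"older continuous diagonal permittivity and permeability close to the identity (Theorem \ref{thm:maxwell}). We do not settle the question for smooth indices which are not separable.

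\medskip
\noindent
A related work is the analysis by Cakoni and Moskow \cite{CaMo} of the transmission eigenvalues of (\ref{Epol}) with a rapidly oscillating index. They combine two-scale asymptotics with the perturbation theory of collectively compact operators. To leading order an eigenvalue sees only the homogenized medium, and its first order correction is a boundary effect, determined by the microstructure at the boundary. Both observations have analogues here. The first order change of a Bloch eigenvalue with respect to the quasimomentum is a flux through the boundary of the period cell, and we choose the microstructure along this boundary so as to make the flux negligible. Homogenization at a much finer scale then lets us prescribe the effective coefficients of (\ref{Epol}) and (\ref{Hpol}) independently, using one mixture of two materials.

Several ideas are borrowed. Placing many periodic blocks in a row, so that each energy lies in a gap of one of them, is the principle of the chirped mirror. Avila \cite{Av} used it to obtain thin spectra for limit periodic Schr\"odinger operators; see \cite{DaFiLu} for the continuum, and \cite{DaFiGo} for separable potentials in several dimensions. In those works the period tends to infinity, while here it is fixed. H\"older coefficients made of resonant oscillations accumulating at a point appear in \cite{CoSp,CaZu}. The proof of Theorem \ref{thm:sep} adapts the method of Christ and Kiselev \cite{ChKi}, in the variational form of \cite{OSTTW}.

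\section{Description of the problem}\label{sec:desc}
Let $d\geq2$ and $Y=[0,1]^d$. Periodic means $\Z^d$-periodic, and $|S|$ is the Lebesgue measure of $S$. A \emph{medium} is a pair $(A,\rho)$ of a real symmetric matrix function and a scalar function, both measurable, periodic, bounded and uniformly positive. We write $\sigma(A,\rho)$ for the spectrum of the self-adjoint operator in $L^2(\R^d,\rho\,dx)$ associated with
\begin{equation}\label{general}
\nabla\cdot A\nabla u+\tau\rho u=0 .
\end{equation}
The union of the spectra of (\ref{Epol}) and (\ref{Hpol}) is then
$$\Sigma(n):=\sigma(I,n)\cup\sigma(n^{-1}I,1).$$
A gap of a closed set $S\subset[0,\infty)$ is a bounded component of $\R\setminus S$. We call $S$ \emph{thin} if
$$\liminf_{\Lambda\to\infty}\Lambda^{-1}|S\cap[0,\Lambda]|=0 .$$
An unbounded closed set with finitely many gaps contains a half line. Hence a thin spectrum has infinitely many gaps.

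\medskip
\noindent
We recall some facts from Floquet--Bloch theory \cite{Ku2}. For $\xi\in\R^d$, let $H^1_\xi$ be the space of $u\in H^1_{loc}(\R^d)$ with $u(x+z)=e^{i\xi\cdot z}u(x)$ for $z\in\Z^d$. Let $\tau_1(\xi)\leq\tau_2(\xi)\leq\dots$ be the eigenvalues of (\ref{general}) in this space. Then
$$\sigma(A,\rho)=\bigcup_{j\geq1}B_j,\qquad B_j:=\tau_j\left([-\pi,\pi]^d\right).$$
The min-max principle gives
\begin{equation}\label{minmax}
\tau_j(\xi)\geq c(j-1)^{2/d},\qquad \left|\tau_j(\xi)^{1/2}-\tau_j(\tilde\xi)^{1/2}\right|\leq C|\xi-\tilde\xi|,
\end{equation}
with constants depending only on $d$ and the bounds of the medium. The first inequality comes from comparison with the Neumann Laplacian on $Y$, and the second from multiplying test functions by $e^{i(\tilde\xi-\xi)\cdot x}$.

When only the coordinate $\xi_i$ varies, the eigenvalues and eigenfunctions can be arranged in analytic branches \cite[Chapter VII]{Ka}. Therefore, outside a discrete subset of each such line, first order perturbation theory gives
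\begin{equation}\label{firstorder}
\frac{\partial\tau_j}{\partial\xi_i}=2\im\int_Y\overline u\,(A\nabla u)_i\,dx
\end{equation}
for some eigenfunction $u\in H^1_\xi$ of $\tau_j(\xi)$ with $\int_Y\rho|u|^2=1$. The field $\im(\overline uA\nabla u)$ is periodic and divergence free. So the right hand side of (\ref{firstorder}) is twice the flux of this field through any cross section $x_i=t$ of the cell.

\medskip
\noindent
We will modify the medium near the faces of $Y$, and it is convenient to simplify it there first. A smooth periodic function $f$ is called \emph{flat} if, for some $w\in(0,1/4)$ and every $i$,
\begin{equation}\label{flat}
\partial_if(x)=0\qquad\text{whenever }|x_i|\leq w .
\end{equation}
For small $w$ choose a smooth function $\gamma_w$ on $\R$ which vanishes on $[-w,w]$ and satisfies $\gamma_w(t+1)=\gamma_w(t)+1$, $|\gamma_w(t)-t|\leq2w$ and $|\gamma_w'|\leq C$. For any smooth periodic $f$, the function $f_w(x)=f(\gamma_w(x_1),\dots,\gamma_w(x_d))$ is flat, and by interpolation
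\begin{equation}\label{flatapprox}
\|f_w-f\|_{C^\alpha}\leq Cw^{1-\alpha},\qquad 0\leq\alpha<1 .
\end{equation}
If $f$ is \emph{separable}, that is, a sum of periodic functions of one coordinate each, then so is $f_w$.

\section{Band estimates: a microstructure on the boundary of the cell}
The aim of this section is to make the flux in (\ref{firstorder}) very small for all eigenfunctions in a wide range of frequencies. We first design a layer in one variable, and then place a copy of it on each face of $Y$.

\subsection{Two-scale asymptotics in the layer}
For an equation $\psi''+Q\psi=0$ with real $Q$, the transfer matrix over $[t,t']$ maps $(\psi,\psi')(t)$ to $(\psi,\psi')(t')$. It is real and has determinant one, and its spectral radius does not change when the variable is rescaled. We begin with a weak grating near resonance,
\begin{equation}\label{mathieu}
\psi''+(1+q+p\cos2y)\psi=0 .
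\end{equation}
Its solutions oscillate on the scale $1$, with amplitudes which vary on the scale $1/p$. Averaging over the fast scale gives the classical instability estimate.

\begin{lemma}\label{lem:grating}
There is $p_0>0$ such that, for $0<p\leq p_0$ and $|q|\leq p/4$, the transfer matrix of (\ref{mathieu}) over any interval of length $N\pi$, $N\in\mathbb N$, has spectral radius at least $e^{Np/2}$.
\end{lemma}
\begin{proof}
By periodicity the matrix is conjugate to the $N$th power of the transfer matrix $T$ over $[0,\pi]$. Write $\psi=z_1\cos y+z_2\sin y$ and $\psi'=-z_1\sin y+z_2\cos y$. Then
$$z'=(q+p\cos2y)\begin{pmatrix}\sin y\cos y&\sin^2y\\-\cos^2y&-\sin y\cos y\end{pmatrix}z .$$
The coefficient is $O(p)$, and integration over $[0,\pi]$ gives
$$T=-\left(I+pK+O(p^2)\right),\qquad K=\frac\pi4\begin{pmatrix}0&2q/p-1\\-2q/p-1&0\end{pmatrix}.$$
The matrices $K$ form a compact family. Their eigenvalues $\pm\frac\pi4(1-4q^2/p^2)^{1/2}$ are simple and have modulus at least $\pi\sqrt3/8>2/3$. Hence $T$ has an eigenvalue of modulus at least $1+2p/3-Cp^2$, which exceeds $e^{p/2}$ for small $p$.
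\end{proof}

\noindent
One grating reflects only a narrow range of wave numbers, so we use a sequence of them. For integers $l\geq3$ set
$$\delta_l=\frac{(\log l)^4}{l},\qquad h_l=\frac1{l(\log l)^2},\qquad t_l=\sum_{i\geq l}h_i .$$
Note that $t_l\to0$. Fix $\zeta\in C_0^\infty(0,1)$ with $\zeta=1$ on $[1/4,3/4]$, and define
\begin{equation}\label{W}
\beta_l(t)=\delta_l\,\zeta\left(\frac{t-t_{l+1}}{h_l}\right)\frac{\sin(2l^2t)}{2l^2},\qquad W=\sum_{L\leq l\leq M}\beta_l .
\end{equation}
Here $L$ is a large integer, and either $M=\infty$ or $M=L^2$. The $\beta_l$ have disjoint supports in $[0,t_L]$, and $W'=\delta_l\cos(2l^2t)$ on the middle half of $[t_{l+1},t_l]$. Since $l^2h_l\geq1$, we have $|\beta_l^{(r)}|\leq C\delta_l\,l^{2r-2}$ for $r=0,1,2$. By interpolation and the disjointness of the supports,
\begin{equation}\label{Wholder}
\|W\|_\infty+\|W'\|_{C^\alpha}\leq C\sup_{l\geq L}\delta_l\,l^{2\alpha}\longrightarrow0\qquad\text{as }L\to\infty,\quad\text{for every }\alpha<\tfrac12 .
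\end{equation}
If $M=\infty$ then $W$ is smooth away from $t=0$. If $M=L^2$ then $W$ is smooth, and
\begin{equation}\label{Wproduct}
\|W\|_\infty\|W''\|_\infty\leq C(\log L)^8L^{-1}\longrightarrow0 .
\end{equation}

\begin{lemma}\label{lem:layer}
Let $0<c_1\leq1\leq C_1$. There are positive constants $c,C,L_0$, depending only on $c_1$ and $C_1$, with the following property. If $L\geq L_0$, $CL^4\leq\tau\leq cM^4$ and $c_1\tau\leq\lambda\leq C_1\tau$, then the transfer matrix of
$$\psi''+(\lambda+\tau W')\psi=0$$
over some subinterval of $[0,t_L]$ has spectral radius at least $\exp(c\log^2\tau)$.
\end{lemma}
\begin{proof}
Let $l=\lfloor\lambda^{1/4}\rfloor$. For $C$ large and $c$ small we have $L\leq l\leq M$, and $l^4$ is comparable to $\tau$. On the middle half of $[t_{l+1},t_l]$, the substitution $y=l^2t$ turns the equation into (\ref{mathieu}) with
$$q=\lambda l^{-4}-1=O(1/l),\qquad p=\tau l^{-4}\delta_l .$$
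Thus $p$ is comparable to $\delta_l$. Since $\delta_l\to0$ and $l\delta_l\to\infty$, we have $p\leq p_0$ and $|q|\leq p/4$ once $L$ is large. In the variable $y$ the interval has length $l^2h_l/2$, so it contains $N\geq l^2h_l/(4\pi)$ full periods. The result follows from Lemma \ref{lem:grating}, because $l^2h_l\delta_l=\log^2l$.
\end{proof}

\subsection{Flux estimates}
A large transfer matrix forces every solution to carry little flux in comparison with its size.

\begin{lemma}\label{lem:flux}
If $T$ is a real $2\times2$ matrix with determinant one, then
$$|\im(\overline{z_1}z_2)|\leq\|T\|^{-1}\,|z|\,|Tz|\qquad\text{for all }z\in\mathbb C^2 .$$
\end{lemma}
\begin{proof}
Real rotations preserve $|z|$ and $\im(\overline{z_1}z_2)$. By the singular value decomposition we may therefore assume $T=\diag(\|T\|,\|T\|^{-1})$. Then $|z_1|\leq\|T\|^{-1}|Tz|$ and $|z_2|\leq|z|$.
\end{proof}

\noindent
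Lemma \ref{lem:layer} does not cover small values of $\lambda/\tau$, which correspond to grazing incidence. These waves will be stopped by total reflection. Let $a$ and $\rho_0$ be positive flat functions, with a common $w$ in (\ref{flat}). Fix $U\in C_0^\infty(-w,0)$ with $U'=-1$ on some interval $J_0$. For $\eta\in(0,1)$ and for $L$ so large that $t_L<w$, we extend $U$ and $W$ with period one and set
\begin{equation}\label{rho}
V=\eta U'+W',\qquad \rho(x)=\rho_0(x)+a(x)\sum_{i=1}^dV(x_i).
\end{equation}
We always choose $\eta$ small first and $L$ large afterwards, so that
$$d\,\|a\|_\infty\left(\eta\|U'\|_\infty+\|W'\|_\infty\right)\leq\tfrac12\min\rho_0 .$$
The additive form of (\ref{rho}) is important. It allows separation of variables in each layer, including the places where that layer crosses the others.

\begin{proposition}\label{prop:bands}
Consider the medium $(aI,\rho)$ with $\rho$ given by (\ref{rho}), where $\eta$ is fixed and $L$ is sufficiently large. If $M=\infty$, then $\sum_j|B_j|<\infty$. If $M=L^2$, then
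\begin{equation}\label{window}
\left|\sigma(aI,\rho)\cap[0,L^7]\right|\leq CL^4,
\end{equation}
where $C$ is independent of $L$.
\end{proposition}
\begin{proof}
All constants in this proof are independent of $L$, $M$, $\xi$ and $\tau$. Let $u\in H^1_\xi$ be a normalized eigenfunction whose eigenvalue satisfies $CL^4\leq\tau\leq cM^4$. Since $a$ is smooth and $\rho$ is bounded, elliptic regularity gives $\|u\|_{H^2(Y)}\leq C\tau$.

We estimate the flux in the direction $x_1$; the other directions are identical. Write $x=(t,x')$ and $Y'=[0,1]^{d-1}$. For $|t|\leq w$, both $a$ and $\tilde\rho:=\rho-aV(t)$ are independent of $t$, and the equation becomes
$$\partial_t^2u+Su+\tau V(t)u=0,\qquad S=a^{-1}\left(\nabla'\cdot a\nabla'+\tau\tilde\rho\right).$$
With the quasiperiodic conditions inherited from $u$, the operator $S$ is self-adjoint in $L^2(Y',a\,dx')$ and has compact resolvent. Let $\phi_m$ be an orthonormal basis of eigenfunctions, with eigenvalues $\lambda_m$. Then $\lambda_m\leq\tau\max(\tilde\rho/a)\leq C_1\tau$. Expanding $u=\sum_m\psi_m(t)\phi_m(x')$, we obtain
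\begin{equation}\label{modes}
\psi_m''+(\lambda_m+\tau V)\psi_m=0\qquad\text{for }|t|<w .
\end{equation}

For every $m$ there is a subinterval of $[-w,w]$ over which the transfer matrix of (\ref{modes}) has norm at least $\exp(c\log^2\tau)$. If $\lambda_m\geq\eta\tau/2$, this is Lemma \ref{lem:layer} with $c_1=\eta/2$. If $\lambda_m<\eta\tau/2$, then on $J_0$ the equation is $\psi_m''=(\eta\tau-\lambda_m)\psi_m$, whose transfer matrix has spectral radius at least $\exp(|J_0|\sqrt{\eta\tau/2})$. The quantity $\im(\overline{\psi_m}\psi_m')$ is constant in $t$. Lemma \ref{lem:flux} and the Sobolev inequality on $(-w,w)$ therefore give
$$|\im(\overline{\psi_m}\psi_m')|\leq Ce^{-c\log^2\tau}\|\psi_m\|_{H^2(-w,w)}^2 .$$
Summing over $m$ by Parseval's identity,
$$\left|\im\int_{Y'}a\,\overline u\,\partial_tu\,dx'\right|\leq Ce^{-c\log^2\tau}\|u\|^2_{H^2(Y)}\leq C\tau^2e^{-c\log^2\tau}.$$

Now let $J$ be a closed interval contained both in $[CL^4,cM^4]$ and in some $[\Lambda,2\Lambda]$. Truncate $\tau_j$ above and below at the endpoints of $J$. By (\ref{minmax}), (\ref{firstorder}) and the last estimate, the truncated function is Lipschitz in each coordinate with constant $C\Lambda^2\exp(-c\log^2\Lambda)$. Its range contains $B_j\cap J$. By (\ref{minmax}) at most $C\Lambda^{d/2}$ bands meet $J$, and so
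$$\sum_j|B_j\cap J|\leq C\Lambda^{2+d/2}e^{-c\log^2\Lambda}.$$
This is summable over dyadic $\Lambda$. Hence the portions of the bands in the range $CL^4\leq\tau\leq cM^4$ have total length at most $C$. For $M=\infty$ the claim follows, since only finitely many bands meet $[0,CL^4]$. For $M=L^2$ it follows because $L^7\leq cL^8$ when $L$ is large.
\end{proof}

\noindent
In (\ref{Hpol}) the coefficient of $\tau$ must remain equal to one. We therefore move the microstructure into the principal part by a change of variables. This makes the medium slightly anisotropic.

\begin{proposition}\label{prop:aniso}
Let $a$ be a positive flat function and let $\gamma>0$. There is a constant $C$ such that for every sufficiently large $L$ one can find a medium $(A,1)$ with $A$ smooth and
$$\|A-aI\|_\infty<\gamma,\qquad\left|\sigma(A,1)\cap[0,L^7]\right|\leq CL^4 .$$
\end{proposition}
\begin{proof}
Take $\rho_0=1$ and $M=L^2$ in (\ref{rho}). We pass from $\rho^{(0)}=1$ to $\rho^{(2d)}=\rho$ in $2d$ steps of the form
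$$\rho^{(m)}=\rho^{(m-1)}+a\,g'(x_i).$$
In the first $d$ steps $g=\eta U$ and $i=1,\dots,d$. In the last $d$ steps $g=W$ and $i=1,\dots,d$. Let $J$ be $[-w,0]$ in the first case and $[0,w]$ in the second. Then $g$ is supported in $J+\Z$, and on the slab $\{x_i\in J\}$ both $a$ and $\rho^{(m-1)}$ are independent of $x_i$. Define
$$\Phi_m(x)=x+\frac{a(x)\,g(x_i)}{\rho^{(m-1)}(x)}\,e_i .$$
This map changes only the $i$th coordinate, and $\det D\Phi_m=\partial_i(\Phi_m)_i=\rho^{(m)}/\rho^{(m-1)}>0$. It is thus a diffeomorphism which commutes with integer translations, maps each slab to itself, and is the identity outside the slabs. In particular $\rho^{(m-1)}\circ\Phi_m=\rho^{(m-1)}$, so $\Phi_m$ pulls $\rho^{(m-1)}dx$ back to $\rho^{(m)}dx$. The composition $\Phi=\Phi_1\circ\dots\circ\Phi_{2d}$ therefore satisfies $\det D\Phi=\rho$.

With a constant independent of $\eta$ and $L$,
$$\|\Phi_m-\mathrm{id}\|_{C^1}\leq C\left(\|g'\|_\infty+\|g\|_\infty\left(1+\|\nabla\rho^{(m-1)}\|_\infty\right)\right).$$
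In the first $d$ steps this is $O(\eta)$. In the others $\|\nabla\rho^{(m-1)}\|_\infty\leq C(1+\|W''\|_\infty)$, so it tends to zero as $L\to\infty$ by (\ref{Wholder}) and (\ref{Wproduct}). Define $A$ by
$$A\circ\Phi=\frac{a\,D\Phi\,(D\Phi)^T}{\det D\Phi}.$$
Then $\|A-aI\|_\infty<\gamma$ if $\eta$ is fixed small enough and $L$ is large. For $u=v\circ\Phi$ we have $\int a|\nabla u|^2=\int A\nabla v\cdot\nabla\overline v$ and $\int\rho|u|^2=\int|v|^2$. Hence $\sigma(A,1)=\sigma(aI,\rho)$, and (\ref{window}) applies.
\end{proof}

\section{Media with infinitely many gaps}
For equation (\ref{Epol}) alone, the layer with $M=\infty$ already gives an explicit example.

\begin{theorem}\label{thm:finite}
Let $d\geq2$, let $n_0$ be smooth, positive and periodic, and let $0<\alpha<1/2$ and $\gamma>0$. There is a positive periodic index $n$ with $\|n-n_0\|_{C^\alpha}<\gamma$ for which the bands of (\ref{Epol}) satisfy
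$$\sum_{j\geq1}|B_j|<\infty .$$
In particular the spectrum has finite measure and infinitely many gaps. The index $n$ is H\"older continuous of every order less than $1/2$, it is smooth away from the hyperplanes $x_i\in\Z$, and it is separable if $n_0$ is.
\end{theorem}
\begin{proof}
By (\ref{flatapprox}) there is a positive flat $\rho_0$ with $\|\rho_0-n_0\|_{C^\alpha}<\gamma/2$, which is separable if $n_0$ is. Let $n=\rho$ be given by (\ref{rho}) with $a=1$ and $M=\infty$. By (\ref{Wholder}), $\|n-\rho_0\|_{C^\alpha}<\gamma/2$ for $\eta$ small and $L$ large, and $n$ has the stated regularity. Proposition \ref{prop:bands} gives the conclusion.
\end{proof}

\noindent
To treat (\ref{Epol}) and (\ref{Hpol}) together, we need a single index which produces the medium of Proposition \ref{prop:bands} in the first equation and that of Proposition \ref{prop:aniso} in the second. This is possible because the two equations homogenize differently. The first sees only the local average of a fine mixture, as in \cite{CaMo}, while the second also sees its geometry.

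We use the $H$-convergence of Murat and Tartar. If $A_k$ $H$-converges to $A$ in the interior of $Y$, then (see \cite[Section 1.2]{Al})
\begin{equation}\label{Hconv}
\left.\begin{array}{l}u_k\rightharpoonup u\text{ in }H^1(Y),\\ \nabla\cdot A_k\nabla u_k\text{ bounded in }L^2(Y)\end{array}\right\}\quad\Longrightarrow\quad A_k\nabla u_k\rightharpoonup A\nabla u\text{ in }L^2(Y).
\end{equation}
This is the only property we need. It also holds when $A_k\to A$ boundedly and almost everywhere. By the product rule it is preserved when $A_k$ and $A$ are multiplied by the same smooth positive function. Lemma \ref{lem:conv} in the Appendix shows that (\ref{Hconv}), together with weak-$*$ convergence of $\rho_k$, implies the convergence of every band.

Fix $0<n_1<n_2$ and put $a_-=1/n_2$, $a_+=1/n_1$. For a volume fraction $\theta\in[0,1]$ let
$$\overline n(\theta)=n_1+(n_2-n_1)\theta,\qquad m_-(\theta)=1/\overline n(\theta),\qquad m_+(\theta)=\theta a_-+(1-\theta)a_+ .$$
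For $0<\theta<1$ we have $a_-<m_-<m_+<a_+$. Let $G_\theta$ be the set of symmetric matrices whose eigenvalues $\lambda_1,\dots,\lambda_d$ satisfy
\begin{equation}\label{Gtheta}
m_-\leq\lambda_i\leq m_+,\qquad\sum_{i=1}^d\frac1{|\lambda_i-a_\pm|}\leq\frac1{|m_--a_\pm|}+\frac{d-1}{|m_+-a_\pm|}\quad\text{for both signs}.
\end{equation}
The following is the attainability part of the description of two-phase composites due to Murat and Tartar \cite{Ta} and to Lurie and Cherkaev \cite{LuCh}; see \cite[Theorems 2.1.2 and 2.2.13]{Al}.

\begin{theorem}\label{thm:G}
Let $\theta:Y\to(0,1)$ and $A$ be measurable, with $A(x)\in G_{\theta(x)}$ almost everywhere. Then there are characteristic functions $\chi_k$ such that $\chi_k\rightharpoonup\theta$ weakly-$*$ in $L^\infty(Y)$ and $\overline n(\chi_k)^{-1}I$ $H$-converges to $A$.
\end{theorem}

\noindent
Set $a_*(\theta)=(m_-+(d-1)m_+)/d$. The functions $\lambda\mapsto|\lambda-a_\pm|^{-1}$ are strictly convex on $(a_-,a_+)$, and $d\geq2$. Hence the matrix $a_*(\theta)I$ satisfies all the inequalities (\ref{Gtheta}) strictly. This leaves room to vary $\theta$ and $A$ independently.

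For $N\in\mathbb N$, let $\mathcal U_N$ be the set of indices $n$ such that
$$\left|\sigma(I,n)\cap[0,\Lambda]\right|+\left|\sigma(n^{-1}I,1)\cap[0,\Lambda]\right|<\Lambda/N\qquad\text{for some }\Lambda>N .$$
If $n$ belongs to every $\mathcal U_N$, then $\Sigma(n)$ is thin.

\begin{proposition}\label{prop:dense}
Let $b>0$ and $\theta_0$ be flat functions with $0<\theta_0<1$, and let $N\in\mathbb N$ and $\gamma>0$. There are a periodic function $\theta$ with $\|\theta-\theta_0\|_\infty<\gamma$, and periodic characteristic functions $\chi_k\rightharpoonup\theta$, such that $b\,\overline n(\chi_k)\in\mathcal U_N$ for all large $k$.
\end{proposition}
\begin{proof}
Apply Proposition \ref{prop:bands} with $a=1$, $\rho_0=b\,\overline n(\theta_0)$ and $M=L^2$. Apply Proposition \ref{prop:aniso} with $a=a_*(\theta_0)/b$. For any prescribed tolerance and all large $L$, we obtain $\rho$ and $A$ which are within that tolerance of $b\,\overline n(\theta_0)$ and $b^{-1}a_*(\theta_0)I$ in the uniform norm, and which satisfy
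\begin{equation}\label{both}
\left|\sigma(I,\rho)\cap[0,L^7]\right|+\left|\sigma(A,1)\cap[0,L^7]\right|\leq CL^4 .
\end{equation}
Define $\theta$ by $b\,\overline n(\theta)=\rho$. By compactness and the strict inequalities noted above, we may fix the tolerance so small that $\|\theta-\theta_0\|_\infty<\gamma$, $0<\theta<1$ and $b(x)A(x)\in G_{\theta(x)}$ for every $x$. We then fix $L$ so large that $L^7>N$ and $CL^4<L^7/N$.

Let $\chi_k$ be given by Theorem \ref{thm:G} for the pair $(\theta,bA)$, and extend it periodically. The indices $b\,\overline n(\chi_k)$ converge weakly-$*$ to $\rho$, and their reciprocals satisfy (\ref{Hconv}) with limit $A$. The result follows from (\ref{both}) and Lemma \ref{lem:conv}.
\end{proof}

\noindent
The measurable subsets of $Y$, modulo null sets, form a complete metric space under the distance $|\omega\triangle\omega'|$. For such a set let $n_\omega$ be the periodic index equal to $n_2$ on $\omega$ and to $n_1$ on $Y\setminus\omega$. The positive continuous periodic functions form an open subset of a Banach space under the uniform norm. Baire's theorem applies in both spaces.

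\begin{theorem}\label{thm:generic}
Let $d\geq2$.
\begin{enumerate}
\item[(i)] For any $0<n_1<n_2$, the set $\Sigma(n_\omega)$ is thin for all $\omega$ in a dense $G_\delta$ set.
\item[(ii)] The set $\Sigma(n)$ is thin for all $n$ in a dense $G_\delta$ set of positive continuous periodic functions.
\end{enumerate}
For all of these indices, the union of the spectra of (\ref{Epol}) and (\ref{Hpol}) has infinitely many gaps.
\end{theorem}
\begin{proof}
A convergent sequence in either space has a subsequence whose indices converge almost everywhere, with common positive bounds. By Lemma \ref{lem:conv}, the condition $n\in\mathcal U_N$ is therefore open in both spaces. It remains to show that it is dense.

For (i), given $\omega$ and $\gamma>0$, choose a flat $\theta_0$ with values in $(0,1)$ and $\|\theta_0-\mathbf 1_\omega\|_{L^1(Y)}<\gamma$. Apply Proposition \ref{prop:dense} with $b=1$. Then
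$$\|\chi_k-\mathbf 1_\omega\|_{L^1(Y)}=\int_\omega(1-\chi_k)+\int_{Y\setminus\omega}\chi_k\longrightarrow\|\theta-\mathbf 1_\omega\|_{L^1(Y)}<2\gamma .$$
So there is a set within distance $2\gamma$ of $\omega$ whose index lies in $\mathcal U_N$.

For (ii), it suffices to approximate a positive flat function $b$. Apply Proposition \ref{prop:dense} with $n_1=1-\gamma$, $n_2=1+\gamma$ and $\theta_0=1/2$, where $0<\gamma<1$. This gives a characteristic function $\chi$ with $b\,\overline n(\chi)\in\mathcal U_N$. By Lemma \ref{lem:conv} the same is true of a sufficiently fine mollification of $\chi$. The resulting index is continuous and differs from $b$ by at most $\gamma\|b\|_\infty$.
\end{proof}

\begin{corollary}\label{cor:contrast}
For any $0<n_1<n_2$ and any $N$, there is a finite union of cubes $\omega\subset Y$ such that $\Sigma(n_\omega)$ has at least $N$ gaps. In particular, any two distinct dielectrics can be arranged into a planar photonic crystal with polygonal interfaces and a complete band gap.
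\end{corollary}
\begin{proof}
Take a set from Theorem \ref{thm:generic}(i) and approximate it in measure by finite unions of cubes. By Lemma \ref{lem:conv} the endpoints of the bands converge along a subsequence, and by (\ref{minmax}) only a bounded number of bands meet a given bounded interval. Hence any $N$ given gaps persist.
\end{proof}

\begin{remark}
{\em The gaps obtained in this way lie at wavelengths much shorter than the period, and at low contrast they are narrow relative to their frequency. Corollary \ref{cor:contrast} is therefore consistent with the thresholds found in numerical searches, where the period is comparable to the wavelength.}
\end{remark}

\section{The separable case}
Theorem \ref{thm:finite} with $n_0=1$ gives a separable index with infinitely many gaps which belongs to $C^\alpha$ for every $\alpha<1/2$. We now show that this exponent cannot be increased. For a continuous function $F$ on $[0,1]$ and an interval $J$, let $F(J)$ denote the increment of $F$ over $J$. The $p$-variation of $F$ is
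$$[F]_p=\sup\Big(\sum_J|F(J)|^p\Big)^{1/p},$$
where the supremum is over all partitions of $[0,1]$ into finitely many intervals.

\begin{lemma}\label{lem:wkb}
Let $n\in C^\alpha(\R)$ have period one, with $1/2<\alpha<1$ and $n\geq2c_0>0$. Then the measure of the set of $s\in[-c_0,c_0]$ for which
\begin{equation}\label{hill}
\psi''+k^2(n+s)\psi=0
\end{equation}
has no nonzero quasiperiodic solution with real quasimomentum tends to zero as $k\to\infty$.
\end{lemma}
\begin{proof}
Such a solution exists when the transfer matrix over $[0,1]$ has trace in $[-2,2]$. Let $\tilde n$ be the mollification of $n$ at scale $1/k$, so that $|n-\tilde n|\leq Ck^{-\alpha}$ and $|\tilde n'|\leq Ck^{1-\alpha}$. Put $\nu=(\tilde n+s)^{1/2}$. For a real solution $\psi$ of (\ref{hill}), the function $z=\nu^{1/2}\psi-ik^{-1}\nu^{-1/2}\psi'$ satisfies $z'=i\varphi'z+f\overline z$, where
$$\varphi(t,s)=k\int_0^t\left(\nu+\frac{n-\tilde n}{2\nu}\right),\qquad f=\frac{\nu'}{2\nu}+\frac{ik(n-\tilde n)}{2\nu}.$$
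Hence $y=e^{-i\varphi}z$ solves $y'=F'\overline y$, with $F(t)=\int_0^tfe^{-2i\varphi}$.

For $|s|\leq3c_0/2$ and large $k$ we have
$$\partial_s\varphi'\geq ck,\qquad|\partial_s^r\varphi'|\leq Ck,\qquad|\partial_s^rf|\leq Ck^{1-\alpha}\qquad(0\leq r\leq3).$$
Write $|F(J)|^2$ as a double integral over $J\times J$. Multiply it by a nonnegative smooth cutoff in $s$, equal to one on $[-c_0,c_0]$ and supported in $|s|<3c_0/2$, and integrate by parts twice in $s$. This gives
$$\int_{-c_0}^{c_0}|F(J)|^2\,ds\leq Ck^{2-2\alpha}\int_J\int_J\frac{dt\,dt'}{(1+k|t-t'|)^2}\leq Ck^{2-2\alpha}|J|\min\left(|J|,k^{-1}\right).$$
Choose $p$ with $1/2<1/p<\alpha$. By Lemma \ref{lem:var}(i) in the Appendix and H\"older's inequality,
$$\left\|\,[F]_p\,\right\|_{L^p(-c_0,c_0)}\leq Ck^{1-\alpha}\sum_{m\geq0}2^{m/p-m/2}\min\left(2^{-m},k^{-1}\right)^{1/2}\leq Ck^{1/p-\alpha}.$$
Thus $[F]_p\to0$ in measure as a function of $s$.

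When $[F]_p$ is small, Lemma \ref{lem:var}(ii) gives $|z(1)-e^{i\varphi(1,s)}z(0)|\leq C[F]_p|z(0)|$. Since $\nu$ is periodic, the real linear map $z(0)\mapsto z(1)$ is conjugate to the transfer matrix. The trace is therefore $2\cos\varphi(1,s)+O([F]_p)$. Finally, $ck\leq\partial_s\varphi(1,s)\leq Ck$, so for $0<\gamma<1$ the set of $s$ with $|\cos\varphi(1,s)|>1-\gamma$ has measure at most $C\sqrt\gamma$. We conclude by letting $k\to\infty$ and then $\gamma\to0$.
\end{proof}

\begin{theorem}\label{thm:sep}
Let $d\geq2$, and let $n(x)=n_1(x_1)+\dots+n_d(x_d)$ be positive, periodic and of class $C^\alpha$ for some $\alpha>1/2$. Then the spectrum of (\ref{Epol}) contains a half line, and it has finitely many gaps.
\end{theorem}
\begin{proof}
We may assume $\alpha<1$. After moving constants between the summands, we may also assume that $\min n_i=2c_0>0$ for every $i$. Let $S_i\subset[-c_0,c_0]$ be the set of $s$ for which (\ref{hill}), with $n_i$ in place of $n$, has a nonzero quasiperiodic solution with real quasimomentum. By Lemma \ref{lem:wkb}, for all large $k$ the complement of each $S_i$ in $[-c_0,c_0]$ has measure less than $c_0/(2d)$.

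For $i\geq3$ choose $s_i\in S_i$ with $|s_i|\leq c_0/(2d)$. As $s_1$ ranges over $[-c_0/2,c_0/2]$, the number $s_2=-s_1-\sum_{i\geq3}s_i$ stays in $[-c_0,c_0]$. So we can choose $s_1$ such that $s_1\in S_1$ and $s_2\in S_2$. Since $\sum_is_i=0$, the product of the corresponding solutions $\psi_i(x_i)$ is a Bloch eigenfunction of (\ref{Epol}) with eigenvalue $k^2$. Thus the spectrum contains a half line. Only finitely many bands start below it, by (\ref{minmax}).
\end{proof}

\section{The three dimensional Maxwell case}
For periodic, bounded and uniformly positive symmetric matrices $\varepsilon$ and $\mu$ on $\R^3$, let $\sigma_{\mathrm M}$ be the spectrum of $\varepsilon^{-1}\curl\mu^{-1}\curl$ in $L^2(\R^3,\varepsilon\,dx)^3$. It is the closure of the set consisting of $0$ and of those $\tau=k^2>0$ for which
\begin{equation}\label{maxwell}
\curl E=ik\mu H,\qquad\curl H=-ik\varepsilon E
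\end{equation}
has a nonzero quasiperiodic solution in $L^2_{loc}$ with real quasimomentum, see \cite{Ku1}.

Write $x=(x',t)$ with $x'\in\R^2$. Let $n(x')$ be a planar index from Theorem \ref{thm:finite} with $n_0=1$, and let $B_i$ be its bands. Let $g(t)=1+W'(t)$, where $M=\infty$ and $L$ is large. For $0<\eta<1$, let $r(t)$ be smooth and periodic with $1\leq r\leq1+\eta$, such that $r=1$ on $[0,1/4]$ and $r=1+\eta$ on an interval $J_0\subset(-1/4,0)$. We set
\begin{equation}\label{epsmu}
\varepsilon=\diag\left(g,\,g,\,\frac nr\right),\qquad\mu=\diag\left(1,\,1,\,\frac n{gr}\right).
\end{equation}

We first separate variables in (\ref{maxwell}). Let $u=\varepsilon_{33}E_3$ and $v=\mu_{33}H_3$, and let $E_\perp=(E_1,E_2)$, $H_\perp=(H_1,H_2)$. Since $\varepsilon E$ and $\mu H$ are divergence free, $\partial_tu=-g\nabla'\cdot E_\perp$ and $\partial_tv=-\nabla'\cdot H_\perp$. The first two components of (\ref{maxwell}) read
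\begin{equation}\label{transverse}
\partial_tE_\perp-\nabla'E_3=ik(H_2,-H_1),\qquad\partial_tH_\perp-\nabla'H_3=-ikg(E_2,-E_1).
\end{equation}
Taking the divergence in $x'$ and using the third components of (\ref{maxwell}), we find
$$-\partial_t\left(g^{-1}\partial_tu\right)-r\Delta'(u/n)=\tau u,\qquad-\partial_t^2v-gr\Delta'(v/n)=\tau gv$$
in the weak sense. Now integrate in $x'$ against $\overline\phi$, where $-\Delta'\phi=sn\phi$ and $\phi$ has the same quasimomentum in $x'$ as the field. Then $s\in\bigcup_iB_i$, and the resulting functions of $t$ solve, respectively,
\begin{equation}\label{TMTE}
-\left(g^{-1}\psi'\right)'+sr\psi=\tau\psi,\qquad\qquad-\psi''+sgr\psi=\tau g\psi .
\end{equation}
The functions $\phi$ are complete, so one of these solutions is nonzero unless $u=v=0$. In that case $E_\perp$ is free of divergence and curl in $x'$, and so it is independent of $x'$. By (\ref{transverse}) its components then solve the second equation in (\ref{TMTE}) with $s=0\in B_1$.

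Let $\tau_j^{1}(s,\xi)$ and $\tau_j^{2}(s,\xi)$ be the eigenvalues of the two problems (\ref{TMTE}) with quasimomentum $\xi\in[-\pi,\pi]$. Since $1\leq r\leq2$, the min-max principle gives, for $s,\tilde s\geq0$,
\begin{equation}\label{SL}
\tau_j^m(s,\xi)\geq s+c(j-1)^2,\qquad|\tau_j^m(s,\xi)-\tau_j^m(\tilde s,\xi)|\leq2|s-\tilde s| .
\end{equation}
The sets $\tau_j^m(B_i\times[-\pi,\pi])$ thus form a locally finite family of compact intervals, and their union contains $0$. We have shown that
\begin{equation}\label{inclusion}
\sigma_{\mathrm M}\subset\bigcup_{m=1,2}\ \bigcup_{i,j}\tau_j^m\left(B_i\times[-\pi,\pi]\right).
\end{equation}

\begin{theorem}\label{thm:maxwell}
There are diagonal periodic matrices $\varepsilon$ and $\mu$ on $\R^3$, H\"older continuous of every order less than $1/2$ and arbitrarily close to the identity in the uniform norm, such that
$$\left|\sigma_{\mathrm M}\cap[0,\Lambda]\right|=O(\sqrt\Lambda)\qquad\text{as }\Lambda\to\infty .$$
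In particular the Maxwell operator has infinitely many spectral gaps.
\end{theorem}
\begin{proof}
The matrices (\ref{epsmu}) have the stated regularity. They are close to the identity when $\|n-1\|_\infty$ and $\eta$ are small and $L$ is large.

Let $\psi$ be a normalized eigenfunction of one of the problems (\ref{TMTE}) with a large eigenvalue $\tau$, and put $\lambda=\tau-s\in[0,\tau]$. Use the vector $z=(\psi,g^{-1}\psi')$ for the first problem and $z=(\psi,\psi')$ for the second. In both cases the transfer matrices are real with determinant one, $\im(\overline{z_1}z_2)$ is constant, and $\|z\|_\infty\leq C\|z\|_{H^1(0,1)}\leq C\tau$.

We claim that some transfer matrix has spectral radius at least $\exp(c\log^2\tau)$. If $\lambda\leq\eta\tau/4$, then on $J_0$ both equations read $\psi''=(\eta s-\lambda)\psi$ with $\eta s-\lambda\geq\eta\tau/4$, and the claim holds. Otherwise we use the interval $[0,t_L]$, where $r=1$. There the second equation is $\psi''+(\lambda+\lambda W')\psi=0$, and Lemma \ref{lem:layer} applies with $\lambda$ in place of $\tau$. For the first problem, $z_2$ solves this same equation and $z_2'=-\lambda z_1$. The transfer matrices of the two problems are therefore conjugate, which proves the claim.

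As in (\ref{firstorder}), $\partial_\xi\tau_j^m=2\im(\overline{z_1}z_2)$ outside a discrete set of $\xi$. By Lemma \ref{lem:flux} its modulus is at most $C\tau^2\exp(-c\log^2\tau)$. For large $\Lambda$, we truncate $\tau_j^m$ at $\Lambda$ and $2\Lambda$ and use (\ref{SL}) to obtain
$$\left|\tau_j^m\left(B_i\times[-\pi,\pi]\right)\cap[\Lambda,2\Lambda]\right|\leq2|B_i|+C\Lambda^2e^{-c\log^2\Lambda}.$$
By (\ref{SL}) and (\ref{minmax}), this set is empty unless $j\leq C\sqrt\Lambda$ and $i\leq C\Lambda$. Since $\sum_i|B_i|<\infty$, (\ref{inclusion}) gives $|\sigma_{\mathrm M}\cap[\Lambda,2\Lambda]|\leq C\sqrt\Lambda$. Summing over dyadic intervals completes the proof.
\end{proof}

\section{Conclusions}
We have shown that uniform ellipticity and continuity of the coefficients do not limit the number of spectral gaps of a periodic medium, in any dimension and at any contrast. The width of a band is controlled by a boundary flux, and a weak microstructure along the faces of the cell makes this flux smaller than any power of the wavelength. Homogenization transfers the effect to mixtures of two given materials, for both polarizations at once. Among separable indices the transition to finitely many gaps occurs at the H\"older exponent $1/2$.

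Several cases remain open. We do not know what happens at the exponent $1/2$ itself, or for smoother indices which are not separable. The two-phase media with infinitely many gaps are only measurable, and for polyhedral interfaces we obtain only an arbitrarily large finite number of gaps. Finally, the example in three dimensions is anisotropic and magnetic. It does not decide whether a purely dielectric crystal of arbitrarily low contrast can have a gap for the full Maxwell system.

\section{Appendix: Technical Lemmas}
We give the proofs of two standard facts used above.

\subsection{Convergence of the bands}
\begin{lemma}\label{lem:conv}
Let $(A_k,\rho_k)$ and $(A,\rho)$ be media with common upper and lower bounds. Assume that (\ref{Hconv}) holds and that $\rho_k\rightharpoonup\rho$ weakly-$*$ in $L^\infty(Y)$. Then for every $j$ the Bloch eigenvalues $\tau_j^k(\xi)$ converge to $\tau_j(\xi)$ uniformly in $\xi$. Consequently $|\sigma(A_k,\rho_k)\cap[0,\Lambda]|\to|\sigma(A,\rho)\cap[0,\Lambda]|$ for every $\Lambda$.
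\end{lemma}
\begin{proof}
Fix $\xi$. For $f\in L^2(Y)$ let $u_k=T_kf\in H^1_\xi$ solve
$$\int_YA_k\nabla u_k\cdot\nabla\overline v+\rho_ku_k\overline v\,dx=\int_Y\rho_kf\overline v\,dx\qquad\text{for all }v\in H^1_\xi,$$
and define $T$ in the same way from $(A,\rho)$. The $T_k$ are uniformly bounded from $L^2(Y)$ to $H^1(Y)$, so they are collectively compact on $L^2(Y)$.

Any subsequence of $u_k$ has a further subsequence converging weakly in $H^1(Y)$ and strongly in $L^2(Y)$ to some $u\in H^1_\xi$. Since $\nabla\cdot A_k\nabla u_k=\rho_k(u_k-f)$ is bounded in $L^2(Y)$, (\ref{Hconv}) allows us to pass to the limit, and we find $u=Tf$. Thus $T_k\to T$ pointwise.

Pointwise convergence and collective compactness imply that the nonzero eigenvalues converge, counted with algebraic multiplicity \cite{An,Os}. Each $T_k$ is self-adjoint for the weight $\rho_k$ and has eigenvalues $(1+\tau_j^k(\xi))^{-1}$. Hence $\tau_j^k(\xi)\to\tau_j(\xi)$. By (\ref{minmax}) the convergence is uniform in $\xi$, and the number of bands meeting $[0,\Lambda]$ is bounded independently of $k$. The last assertion follows.
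\end{proof}

\subsection{Two estimates for the $p$-variation}
The second estimate below is a special case of the results of \cite{Ly}.
\begin{lemma}\label{lem:var}
Let $1<p<2$ and $F\in C^1([0,1],\mathbb C)$.
\begin{enumerate}
\item[(i)] If $\mathcal D_m$ is the set of dyadic subintervals of $[0,1]$ of length $2^{-m}$, then
$$[F]_p\leq2\sum_{m\geq0}\Big(\sum_{J\in\mathcal D_m}|F(J)|^p\Big)^{1/p}.$$
\item[(ii)] There are $c_p,C_p>0$ such that, if $[F]_p\leq c_p$ and $y'=F'\overline y$, then
$$|y(1)-y(0)|\leq C_p[F]_p\,|y(0)| .$$
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), by continuity it suffices to consider partitions with dyadic rational endpoints. Each interval of such a partition is a finite union of nonoverlapping dyadic intervals, with at most two of each length. No dyadic interval is used twice, and the claim follows from Minkowski's inequality.

For (ii), let $[F]_{p,J}$ denote the $p$-variation on $J=[t_0,t_1]$. Young's inequality \cite{Yo} states that, for $p<2$,
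$$\left|\int_J\left(\overline{y(t)}-\overline{y(t_0)}\right)dF(t)\right|\leq C[y]_{p,J}[F]_{p,J}.$$
Hence $|y(J)|\leq C(|y(0)|+[y]_p)[F]_{p,J}$. Over any partition $\sum_J[F]_{p,J}^p\leq[F]_p^p$, and so $[y]_p\leq C(|y(0)|+[y]_p)[F]_p$. Since $y$ is $C^1$, $[y]_p$ is finite. For small $[F]_p$ it can therefore be absorbed into the left hand side.
\end{proof}

\end{document}
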